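\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsthm,amsmath,amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Ric}{\mathrm{Ric}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{coro}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}
\newtheorem*{que}{Question}

\title{Allen-Cahn equation and the selection of degenerate minimal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a balancing law, and a converse to it, that governs which degenerate minimal hypersurfaces are limit interfaces of the Allen-Cahn equation. The selecting quantity is the total curvature $\int |A|^2+\Ric(\nu,\nu)$. For analytic metrics it is locally constant on multiplicity one limit interfaces. In positive Ricci curvature it gives the second term of the Allen-Cahn widths and singles out the min-max limits. We also show that nondegeneracy cannot be removed from the theorem of Pacard and Ritor\'e, whatever the multiplicity.
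\end{abstract}

\maketitle

\section{Introduction}

Which minimal hypersurfaces are limits of solutions of the Allen-Cahn equation? Nondegenerate separating ones always are, while some degenerate ones are known not to be. In this article we show that the choice is governed by the \emph{total curvature}
\[\cB(\Sigma)=\int_\Sigma |A|^2+\Ric(\nu,\nu).\]
In particular, we prove that:
\begin{enumerate}
\item[(i)] a multiplicity one limit interface satisfies a balancing law between the area and $\cB$, and this gives a necessary and sufficient criterion in the simplest kinds of degeneracy;
\item[(ii)] for every analytic metric, $\cB$ is locally constant on such limit interfaces;
\item[(iii)] in positive Ricci curvature and dimensions $3$ to $7$, Allen-Cahn min-max picks, among the two-sided minimal hypersurfaces of least area, those with the largest $\cB$; and
\item[(iv)] every connected, two-sided, degenerate minimal hypersurface fails to be a limit interface, with any multiplicity, after a change of the metric that preserves its $2$-jet along the hypersurface.
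\end{enumerate}
\medskip

Throughout, $(M^n,g)$ is closed and connected, $n\geq3$, and hypersurfaces are smooth, closed and embedded. We consider
\begin{equation}\label{AC}
\e^2\Delta u=W'(u),\qquad W(u)=\tfrac14(1-u^2)^2, \tag{AC}
\end{equation}
with energy $E_\e(u)=\int_M e$, where $e=\frac\e2|\nabla u|^2+\frac1\e W(u)$. Let $\HH(s)=\tanh(s/\sqrt2)$ and
\[2\sigma=\int_\R \HH'^2\,ds,\qquad \kappa=\frac1{4\sigma}\int_\R s^2\,\HH'^2\,ds=\frac{\pi^2-6}{12}.\]
A minimal hypersurface $\Sigma$ is a \emph{limit interface} if it is the Hausdorff limit of the nodal sets of nonconstant solutions $u_j$ with $\e=\e_j\downarrow0$. No bound on energy or index is part of this definition. It has \emph{multiplicity one} if the energy measures converge to $2\sigma\mathcal H^{n-1}|_\Sigma$. In that case $\Sigma$ is \emph{separating}, that is, it is the common boundary of disjoint open sets $M_\pm$ that fill $M\setminus\Sigma$, and $u_j\to\pm1$ on $M_\pm$ up to sign \cite{HT,Guaraco}.

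Pacard and Ritor\'e \cite{PR} proved that nondegenerate separating minimal hypersurfaces are limit interfaces; see \cite{DPP} for a variational proof and \cite{GMN} for uniqueness. Caju and Gaspar \cite{CajuGaspar} allowed Jacobi fields that come from isometries. The first degenerate counterexamples, due to Mantoulidis \cite{Mrigid}, are unions of slices of a product. Chen and Gaspar \cite{ChenGaspar} found connected ones in capped cylinders, and deduced that Allen-Cahn min-max can produce fewer hypersurfaces than Almgren-Pitts min-max. These counterexamples are stable and totally geodesic, and the arguments use the symmetries of the ambient space. We are not aware of an earlier obstruction in positive Ricci curvature, or of a criterion that applies to general metrics.\medskip

Let $\Sigma$ be a separating minimal hypersurface, $J=\Delta+|A|^2+\Ric(\nu,\nu)$ its Jacobi operator, and $K=\ker J$ with the $L^2$ inner product. The Lyapunov-Schmidt reduction (Section \ref{reduced}) gives normal graphs $\Sigma_a$ over $\Sigma=\Sigma_0$, for $a$ in a small ball $D\subset K$. The minimal hypersurfaces near $\Sigma$ are exactly the $\Sigma_a$ for which $a$ is a critical point of $\cA(a)=|\Sigma_a|$. We write $\cB(a)=\cB(\Sigma_a)$. Our main result is:

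\begin{thmA}
Let $\Sigma$ be a separating minimal hypersurface, and let $D$ be small enough.
\begin{enumerate}
\item[(i)] If $a_0\in D$ and $\Sigma_{a_0}$ is the multiplicity one limit interface of solutions $u_j$, then there are $a_j\to a_0$ such that $\{u_j=0\}$ lies within $O(\e_j)$ of $\Sigma_{a_j}$ and
\begin{align}
\nabla\cA(a_j)&=\kappa\e_j^2\,\nabla\cB(a_0)+o(\e_j^2),\label{balance}\\
\tfrac1{2\sigma}E_{\e_j}(u_j)&=\cA(a_j)-\kappa\e_j^2\,\cB(a_0)+o(\e_j^2).\label{energy}
\end{align}
\item[(ii)] Conversely, for small $\e$ there is a continuous map $G_\e\colon \overline D\to K$ with
\[\big|G_\e-\nabla(\cA-\kappa\e^2\cB)\big|\leq C\big(\e^3+\e^2|\nabla\cA|\big),\]
each of whose zeros gives a solution of \eqref{AC}. If $G_{\e_j}(a_j)=0$, $\e_j\downarrow0$ and $a_j\to a_0$, then $\Sigma_{a_0}$ is the multiplicity one limit interface of these solutions.
\item[(iii)] If $\Sigma$ is connected and stable, and is a limit interface of any sequence, then it is a multiplicity one limit interface of some sequence.
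\end{enumerate}
\end{thmA}

No assumption is made on the nullity, on integrability, or on the Morse index of $u_j$. The following criteria are the simplest consequences.

\begin{coro}
Let $\Sigma$ be a separating minimal hypersurface.
\begin{enumerate}
\item[(a)] Suppose that $\cA$ is constant, so that all the $\Sigma_a$ are minimal. If $\Sigma$ is a multiplicity one limit interface, then $\nabla\cB(0)=0$. If $0$ is a nondegenerate critical point of $\cB$, then $\Sigma$ is one.
\item[(b)] Suppose that $\dim K=1$ and $\cB'(0)\neq0$. Then $\Sigma$ is a multiplicity one limit interface if and only if $\cB'(0)\cA'(a)>0$ at points $a$ arbitrarily close to $0$.
\item[(c)] Let $n=3$. Assume the hypotheses of (b), or that $\cA$ is constant and $0$ is not a degenerate critical point of $\cB$. Then $\Sigma$ is a multiplicity one limit interface if and only if it \emph{persists under the Ricci flow} $g(s)$ starting at $g$, meaning that it is a smooth limit of $g(s_j)$-minimal surfaces for some $s_j\downarrow0$.
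\end{enumerate}
\end{coro}

\begin{rmk}
By Theorem A(iii), the words ``multiplicity one'' can be deleted from the Corollary when $\Sigma$ is connected and stable. For connected unstable $\Sigma$, bounds on energy and index force multiplicity one when $n=3$ \cite{CM}, and when $n\leq7$ and $\Ric>0$ \cite{LLWWWW}. The necessary conditions then apply to all sequences with such bounds.
\end{rmk}

For analytic metrics, area is locally constant on the space of minimal hypersurfaces. Limit interfaces have a second such invariant, however degenerate they are.

\begin{thmB}
Let $g$ be real-analytic and let $\Sigma$ be a separating minimal hypersurface. Every multiplicity one limit interface $\Gamma$ that is sufficiently close to $\Sigma$ in the smooth topology satisfies $\cB(\Gamma)=\cB(\Sigma)$.
\end{thmB}

Thus a compact analytic arc of minimal hypersurfaces along which $\cB$ is not constant contains only finitely many multiplicity one limit interfaces.\medskip

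We now turn to min-max theory. Let $c_\e(p)$ be the Allen-Cahn widths of \cite{GG} and $\omega_p$ the volume spectrum. By \cite{GG,Dey}, $c_\e(p)\to2\sigma\omega_p$ as $\e\to0$. We call $u$ a \emph{$p$-min-max solution} if it solves \eqref{AC}, has energy $c_\e(p)$, and has Morse index at most $p$.

\begin{thmC}
Let $3\leq n\leq7$ and $\Ric>0$. Suppose that $p=1$, or that $g$ is real-analytic and $p$ is arbitrary. There is $\beta_p>0$ such that
\[c_\e(p)=2\sigma\big(\omega_p-\kappa\beta_p\,\e^2\big)+o(\e^2),\]
and every limit interface $\Sigma$ of $p$-min-max solutions has $\cB(\Sigma)=\beta_p$. Moreover,
\[\beta_1=\max\{\cB(\Gamma)\mid \Gamma\text{ is two-sided and minimal, and }|\Gamma|=\omega_1\}.\]
\end{thmC}

Our last theorem holds with no restriction on multiplicity, energy or index.

\begin{thmD}
Let $\Sigma$ be a connected, two-sided, degenerate minimal hypersurface of $(M,g)$. There are metrics $g'$, arbitrarily $C^2$-close to $g$ and with the same $2$-jet as $g$ along $\Sigma$, for which $\Sigma$ is not a limit interface.
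\end{thmD}

Together with \cite{PR}, this shows that a connected separating minimal hypersurface is a limit interface for all metrics with a given $2$-jet along it if and only if it is nondegenerate.\medskip

\noindent\textbf{Example.} In Section \ref{any} we give metrics on $S^n$, arbitrarily close to the round metric in $C^\infty$, with a circle of totally geodesic round spheres of equal area. Exactly two of these spheres are limit interfaces. For $n\leq7$, the circle is an optimal Almgren-Pitts sweepout, and all $1$-min-max solutions converge to a single one of its spheres.\medskip

The idea behind \eqref{balance} is that a transition layer behaves like an average of the hypersurfaces parallel to it, with variance $2\kappa\e^2$, and $-\cB$ is the second derivative of their area. Curvature corrections of this kind are familiar from formal asymptotics. The difficulty is to reach accuracy $o(\e^2)$ for arbitrary solutions near a degenerate hypersurface. We do so by comparing two computations of the integral of the discrepancy. One comes from an inner variation, and the other from a weighted Bochner formula (Lemma \ref{bochner}). Their leading terms agree, which forces the tilt of the layer to be of lower order.

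Several ingredients come from earlier work. The equation for the discrepancy goes back to Modica \cite{Modica}, and appears in the form used here in \cite{LLWWWW0}. The height estimate follows Allard \cite{Allard}. The construction in Theorem A(ii) follows the scheme of \cite{PR}, with a spectral estimate in the spirit of \cite{XChen}. Theorem A(iii) uses barriers as in \cite{GMN,ChenGaspar}, and Theorem D is modeled on the Kazdan-Warner identity \cite{KW}. Second order estimates for transition layers were proved in \cite{WW,CM,Mpmc}, and variations of a related energy of hypersurfaces were studied in \cite{MKS}; we do not use these. Ye's theorem \cite{Ye} on small constant mean curvature spheres is an analogous selection result.

Theorem A says nothing when $\cA$ and $\cB$ are both constant. This happens in the cylinders of \cite{ChenGaspar}, where the selection is a global effect. In three-dimensional space forms, $\cB$ is determined by area and genus.

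\begin{que}
What replaces $\cB$ at order $\e^4$? Is every minimal surface of the round $S^3$ a limit interface?
\end{que}

\section{The discrepancy and the stress-energy tensor}

\subsection{The discrepancy}
Define functions on $\R$ by
\[q=\HH'^2,\qquad b=\HH''/\HH'=-\sqrt2\,\HH,\qquad w(s)=2\int_s^\infty rq(r)\,dr,\qquad\zeta=w/q.\]
Then $q'=2bq$, $-b'=1-\HH^2$, and $\int w=8\sigma\kappa$. The function $\zeta$ is even and comparable to $1+|s|$, and it solves $\frac12\zeta'+b\zeta=-s$. For $s>0$, differentiate $\zeta(s)=2\int_0^\infty(s+r)\frac{q(s+r)}{q(s)}dr$. Since $b$ is decreasing, we get $\zeta'(s)\leq2\int_0^\infty e^{2b(s)r}dr=1/|b(s)|$. Hence
\[\vartheta:=1+\tfrac12b\zeta'\geq\tfrac12 .\]

A nonconstant solution $u$ takes values in $(-1,1)$ and has a nonempty nodal set $Z$. Write $u=\HH(z/\e)$ and $P=1-|\nabla z|^2$. On $M$, the functions $q,b,w,\zeta,\vartheta$ are always evaluated at $z/\e$. The equation, the energy density and the discrepancy $\xi=\frac1\e W(u)-\frac\e2|\nabla u|^2$ become
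\[\e\Delta z=bP,\qquad e=\frac q{2\e}\big(1+|\nabla z|^2\big),\qquad\xi=\frac q{2\e}P.\]

\begin{lem}\label{bochner}
Every nonconstant solution satisfies
\begin{equation}\label{boch}
\int_M\xi\ \geq\ \frac{\e^2}2\int_M\frac w\e\big(|\nabla^2z|^2+\Ric(\nabla z,\nabla z)\big)+\frac14\int_M\frac q\e P^2.
\end{equation}
If $\Ric\geq-k$ with $k\geq0$, then $P\geq-2k\e^2\zeta$. If $\Ric\geq k>0$, then $P\geq\min\{1,k\e^2\}$.
\end{lem}

\begin{proof}
Rescale the metric so that $\e=1$. The operator
$\mathcal L\varphi=-\frac12\Delta\varphi-b\langle\nabla z,\nabla\varphi\rangle-b'|\nabla z|^2\varphi$
is symmetric with respect to $q\,d\mathrm{vol}$. The Bochner formula and the equation for $\zeta$ give
\[\mathcal LP=\mathcal Q:=|\nabla^2z|^2+\Ric(\nabla z,\nabla z),\qquad \mathcal L\zeta=1-\vartheta P.\]
Therefore $\int w\mathcal Q=\int qP(1-\vartheta P)$, which implies \eqref{boch}.

Suppose that $\Ric\geq-k$ and $\min P/\zeta=-m<0$. At the minimum point,
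\[0\geq\mathcal L(P+m\zeta)=\mathcal Q+m(1+\vartheta|P|)\geq\big(\tfrac m2-k\big)|\nabla z|^2,\]
because $|\nabla z|^2=1+|P|$ there. So $m\leq2k$. If $\Ric\geq k>0$, then at a minimum point of $P$ we have $(1-u^2)|\nabla z|^2P\geq k|\nabla z|^2$, so $P=1$ or $P\geq k$.
\end{proof}

\begin{lem}\label{decay}
If $\e$ is small depending on $(M,g)$, then $|z|\leq C$, $|\nabla z|\leq2$, and
\begin{equation}\label{xilow}
\xi\geq-C\e(\e+|z|)\,e.
\end{equation}
Moreover, $|z|\geq c_n\dist(\cdot,Z)-C_n\e$, where $c_n,C_n>0$ depend only on $n$.
\end{lem}

\begin{proof}
Lemma \ref{bochner} gives $|\nabla z|^2\leq1+C\e(\e+|z|)$. Since $\max|z|\leq\mathrm{diam}(M)\max|\nabla z|$, the first three claims follow.

Choose $L=L(n)$ so that balls of radius $L\e$ have first Dirichlet eigenvalue at most $1/(2\e^2)$. Let $\varphi$ be the eigenfunction, with $\max\varphi=1$. If $u>0$ on the closed ball, then sliding the subsolutions $s\varphi$, $0\le s\leq\frac12$, gives $u\geq\varphi/2$. Hence $|u|\geq c(n)>0$ where $\dist(\cdot,Z)>L\e$, and there $\e^2\Delta(1-|u|)\geq c(n)(1-|u|)$. Iterating the maximum principle on balls of radius $\e$, we obtain $1-|u|\leq Ce^{-c\dist(\cdot,Z)/\e}$. This is the last claim.
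\end{proof}

\subsection{Inner variations}
The tensor $T=e\,g-\e\,du\otimes du$ is divergence free. It satisfies $\xi g\leq T\leq eg$ and $\tr T=(n-1)e+\xi$.

Let $\Gamma$ be a two-sided hypersurface. In Fermi coordinates $(y,t)$ on a tube $\{|t|<r\}$ we have $g=dt^2+g_t$. Functions on $\Gamma$ are extended independently of $t$. The parallel hypersurfaces $\Gamma_t$ have mean curvature
\[H_t=\Delta t=H-Vt+\tfrac12\ddot Ht^2+O(|t|^3),\qquad V=|A|^2+\Ric(\nu,\nu).\]
Let $J=\Delta_\Gamma+V$. We define the \emph{tilt} $\tau=\e|\nabla^\top u|^2$, where $\nabla^\top$ is the gradient along $\Gamma_t$.

\begin{lem}\label{inner}
For $\phi,\psi\in C^\infty(\Gamma)$, let $X=(\phi+t\psi)\partial_t+Y$, where $Y=-\int_0^t\nabla^{g_s}(\phi+s\psi)\,ds$. Then
\begin{equation}\label{TX}
\langle T,\nabla X\rangle=\psi(\xi+\tau)+e\tr S-\e S(\nabla^\top u,\nabla^\top u),
\end{equation}
where $S$ is a symmetric tensor tangent to $\Gamma_t$ with $S=\phi A+O(|t|)$ and
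\[\tr S=H(\phi+t\psi)-tJ\phi+t^2\big(R\phi-V\psi-\tfrac12\Delta_\Gamma\psi\big)+O(|t|^3).\]
Here $R$ is a linear differential operator on $\Gamma$. If $H=0$, then $\int_\Gamma R\phi=\frac12\int_\Gamma\ddot H\phi$.
\end{lem}

\begin{proof}
The choice of $Y$ cancels the mixed terms in $\mathcal L_Xg$. Thus $\frac12\mathcal L_Xg=\psi\,dt^2+S$, with $S=(\phi+t\psi)\nabla^2t+\frac12\mathcal L_Yg_t$ and the last Lie derivative taken along $\Gamma_t$. Since $T(\partial_t,\partial_t)=\xi+\tau$, this gives \eqref{TX}. Next, expand $\tr S=(\phi+t\psi)H_t+\dv_{g_t}Y$ in $t$, and let $R\phi$ be the coefficient of $t^2$ when $\psi=0$. For $\psi=0$ we have $\int_{\Gamma_t}\tr S=\int_{\Gamma_t}\phi H_t$. If $H=0$, the area element of $\Gamma_t$ is $1+O(t^2)$, and comparing the coefficients of $t^2$ proves the last claim.
\end{proof}

If $Z\subset\{|t|\leq r/2\}$, then by Lemma \ref{decay} the integral of \eqref{TX} over the tube is $O(e^{-c/\e})$. Boundary terms and exterior contributions of this size will be omitted.

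\subsection{The reduced area}\label{reduced}
Let $\Sigma$ be separating and minimal, with $\nu$ pointing into $M_+$. The $L^2(\Sigma)$-gradient $\mathsf M(v)$ of the area of the normal graph of $v$ has linearization $-J$ at $0$. By the implicit function theorem, for small $a\in K$ there is a unique small $v_a\in a+K^\perp$ with $\mathsf M(v_a)\in K$. Let $\Sigma_a$ be its graph. Then $\mathsf M(v_a)=\nabla\cA(a)$.

We identify functions on $\Sigma_a$ and on $\Sigma$, and use a subscript $a$ for the quantities attached to $\Sigma_a$. Let $1/m_a$ be the volume density of the Fermi coordinates of $\Sigma$, evaluated along $\Sigma_a$. For $\phi\in K$, let $\phi_a$ be the normal speed of $\Sigma_{a+s\phi}$ at $s=0$.

\begin{lem}\label{red}
If $D$ is small, then for $a\in\overline D$ and $\phi,\mu\in K$ with $|\phi|\le1$:
\begin{enumerate}
\item[(a)] $H_a=m_a\nabla\cA(a)$ and $\int_{\Sigma_a}m_a\mu\,\phi_a=\langle\mu,\phi\rangle$;
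\item[(b)] $J_a\phi_a\in m_aK+O(|\nabla\cA(a)|)$;
\item[(c)] $\int_{\Sigma_a}\ddot H_a\phi_a=-\langle\nabla\cB(a),\phi\rangle+O(|\nabla\cA(a)|)$;
\item[(d)] every smooth function is uniquely of the form $J_af+m_a\mu$, with $\mu\in K$ and $f\perp m_aK$ in $L^2(\Sigma_a)$.
\end{enumerate}
\end{lem}

\begin{proof}
A variation $\dot v$ of the graph has normal speed $\varphi$ with $m_a\varphi\,d\Sigma_a=\dot v\,d\Sigma$. This gives (a). The derivative of $H_a$ in the direction $\phi$ is $-J_a\phi_a$ plus a tangential derivative of $H_a$, so (b) follows by differentiating (a). When a hypersurface $\Gamma$ moves with normal speed $\varphi$, so do its parallels, and the first variation of $|\Gamma_t|$ is $\int_{\Gamma_t}\varphi H_t$. Differentiating twice in $t$ shows that the first variation of $\int_\Gamma(H^2-V)$ is $\int_\Gamma\varphi(\ddot H-3HV+H^3)$. This gives (c). Finally, (d) holds at $a=0$ and is an open condition in H\"older spaces.
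\end{proof}

\section{The balancing law and Proofs of Theorems A and B}

\subsection{Necessity of the balancing law}

\begin{proof}[Proof of Theorem A(i)]
We may assume that $u_j\to\pm1$ on the positive and negative sides of $\Sigma_{a_0}$.\smallskip

\noindent\emph{Step 1: centering.} Let $t_a$ be the signed distance to $\Sigma_a$. Fix a cutoff $\chi$ that equals $1$ near all the $\Sigma_a$, and define $F_j\colon D\to K$ by $\langle F_j(a),\mu\rangle=\int\chi\,m_a\mu\,t_a\,e_j$. These maps converge in $C^1$ to a map that vanishes at $a_0$. Its derivative there is $-2\sigma\,\mathrm{Id}$, by Lemma \ref{red}(a). So $F_j(a_j)=0$ for some $a_j\to a_0$.

We now drop the index $j$, use the Fermi coordinates of $\Gamma=\Sigma_{a_j}$, and integrate over a fixed thin tube. We have
\begin{equation}\label{center}
\int t\,m_a\mu\,e=0\qquad\text{for all }\mu\in K.
\end{equation}
Set
\[\lambda=\nabla\cA(a_j),\qquad h=\max_Z|t|,\qquad\delta=\e+h+|\lambda|,\]
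so that $\delta\to0$. Each normal segment meets $Z$, so Lemma \ref{decay} gives
\begin{equation}\label{zt}
c(|t|-h)-C\e\leq|z|\leq2(|t|+h).
\end{equation}
As the energy is bounded, $\int|t|^ie\leq C\delta^i$ for $i\le3$. Lemma \ref{inner} with $(\phi,\psi)=(0,1)$ yields
\begin{equation}\label{first}
\int\xi+(1+o(1))\int\tau=\int Vt^2e+O(|\lambda|\delta+\delta^3).
\end{equation}
By \eqref{xilow} and \eqref{zt}, $\int\xi\geq-C\e\delta$. Hence $\int\tau\leq C\delta^2$. Lemma \ref{inner} with $\psi=0$ yields
\begin{equation}\label{second}
\int\big(H\phi-tJ\phi+t^2R\phi\big)e=O\Big(\delta^3+\int\tau\Big).
\end{equation}
Apply this to $\phi_a$, with $\phi\in K$. By Lemma \ref{red}(a),(b) and \eqref{center},
\begin{equation}\label{force}
2\sigma\langle\lambda,\phi\rangle+\int t^2(R\phi_a)\,e=o(|\lambda|)+O\Big(\delta^3+\int\tau\Big).
\end{equation}
In particular, $|\lambda|\leq C\delta^2$. By Lemma \ref{red}(d), any smooth $\psi$ has the form $J_{a_0}\phi+m_{a_0}\mu$. So \eqref{center} and \eqref{second} imply
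\begin{equation}\label{moment}
\int t\psi\,e=o(\delta)\qquad\text{for every smooth }\psi.
\end{equation}

\noindent\emph{Step 2: a height bound.} We claim that
\begin{equation}\label{height}
h^2\leq C\Big(\int t^2e+\e^2+|\lambda|^2\Big).
\end{equation}
Let $F=t^2+\e^2+\e h+|\lambda|^2$. By \eqref{TX} with $(\phi,\psi)=(0,1)$, \eqref{xilow} and \eqref{zt}, we have $\langle T,\nabla^2F\rangle\geq-CFe$. Fix $x_0\in Z$. Put $\gamma(x)=(1-x)_+^3$, $x=\dist(x_0,\cdot)^2/\varrho^2$ and $\Phi=\gamma(x)$. Since $T\leq eg$ and $\tr T\geq(n-1-C\e)e$,
\[\langle T,\nabla^2\Phi\rangle\leq2\varrho^{-2}\big[2x\gamma''+(n-1)\gamma'+C(\e+\varrho^2)|\gamma'|\big]e.\]
As $T$ is symmetric and divergence free, $\int F\langle T,\nabla^2\Phi\rangle=\int\Phi\langle T,\nabla^2F\rangle$. Using $\gamma\leq|\gamma'|$, we find that $I(\varrho)=\varrho^{1-n}\int|\gamma'(x)|Fe$ satisfies $\varrho I'\geq-C(\e+\varrho^2)I$. Integrating from $\e$ to a fixed radius gives $I(\e)\leq C\int Fe$. On $B_\e(x_0)$ we have $|z|\leq2\e$, so $e\geq c/\e$ and $I(\e)\geq cF(x_0)$. Taking the maximum over $x_0$ and absorbing the term $\e h$ proves \eqref{height}.\smallskip

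\noindent\emph{Step 3: the scale is $\e$.} Let $\Psi(u)=\int_0^u\sqrt{2W}$ and $f(y)=-\frac1{2\sigma}\int_{-r}^r\Psi(u(y,t))\,dt$. Then $|f|\leq C\delta$ and
\[\int_\Gamma|\nabla f|\leq C\Big(\int e\Big)^{1/2}\Big(\int\tau\Big)^{1/2}\leq C\delta.\]
Along a subsequence, $f/\delta\to\hat f$ almost everywhere and $\e/\delta\to\ell\in[0,1]$. On each normal segment,
\[\rho(y):=\int e\,dt\geq\int\partial_t\Psi(u)\,dt+\frac12\int\e^{-1}\big(\e u_t-\sqrt{2W(u)}\big)^2dt,\]
and the first term on the right tends to $2\sigma$ uniformly. Multiplicity one therefore gives $\rho\to2\sigma$ in $L^1$, and almost everywhere along a further subsequence.

Fix $y$ with $\rho(y)\to2\sigma$, and let $t_0$ be a zero of $u(y,\cdot)$. The last integral above tends to $0$, so $u(y,t_0+\e s)\to\HH(s)$ locally uniformly. This profile accounts for all the energy of the segment. Thus $\e\,e(y,t_0+\e s)\,ds\to q(s)\,ds$ with no loss of mass, and $u(y,t_0+\e s)$ has the sign of $s$ for $|s|\geq1$. Since $|\Psi(u)-\sigma\sgn u|\leq CW(u)$, it follows that $f(y)-t_0=o(\e)$. Using also the bound on $\int|t|^3e$, we conclude that
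\[\delta^{-i}\int\psi\,t^ie\longrightarrow\int_{\Sigma_{a_0}}\psi\int_\R(\hat f+\ell s)^iq(s)\,ds,\qquad i=1,2,\]
for continuous $\psi$. By \eqref{moment}, $\hat f=0$. Then \eqref{height} and $|\lambda|\leq C\delta^2$ force $\ell>0$. The argument applies to every subsequence, so
\begin{equation}\label{variance}
\delta\leq C\e,\qquad\int\psi\,t^2e=4\sigma\kappa\e^2\int_{\Sigma_{a_0}}\psi+o(\e^2).
\end{equation}

\noindent\emph{Step 4: the tilt is $o(\e^2)$.} By \eqref{first} and \eqref{variance},
\begin{equation}\label{upper}
\int\xi+\int\tau=4\sigma\kappa\e^2\cB(a_0)+o(\e^2).
\end{equation}
Blow up at scale $\e$ at points with $|t|=O(\e)$. By \eqref{zt}, the limits are entire solutions that tend to $\pm1$ uniformly as $x_n\to\pm\infty$. Such solutions are translates of $\HH(x_n)$, by the resolution of Gibbons' conjecture \cite{BHM}. Hence
\begin{equation}\label{flat}
\nabla z-\nabla t\to0\quad\text{uniformly on }\{|t|\leq L\e\},\text{ for every }L.
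\end{equation}
By \eqref{flat} and \eqref{zt}, the measures $\frac w\e\,d\mathrm{vol}$ converge to $8\sigma\kappa\,\mathcal H^{n-1}|_{\Sigma_{a_0}}$, and $\int\frac w\e|\nabla z-\nabla t|\to0$. Integration by parts gives
\[\int\frac w\e\langle\nabla^2z,\nabla^2t\rangle=-\int\frac w\e\langle\nabla z,\dv\nabla^2t\rangle-\int\frac{w'}{\e^2}\,\nabla^2t(\nabla z,\nabla z).\]
Since $\langle\nabla t,\dv\nabla^2t\rangle=-|\nabla^2t|^2$, the first term tends to $8\sigma\kappa\int|A|^2$. The second is at most $C\e^{-1}\int|z/\e|\,\tau$ in absolute value. Splitting at $|z|=\sqrt\e$ and using $\int\tau\leq C\e^2$, we see that it tends to $0$. Now insert $|\nabla^2z|^2\geq2\langle\nabla^2z,\nabla^2t\rangle-|\nabla^2t|^2$ in \eqref{boch}:
\[\int\xi\geq4\sigma\kappa\e^2\cB(a_0)+\frac14\int\frac q\e P^2-o(\e^2).\]
Comparing with \eqref{upper}, and using \eqref{boch} once more, we get
\begin{equation}\label{small}
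\int\tau+\int\frac q\e P^2=o(\e^2),\qquad\int\frac w\e|\nabla^2z|^2\leq C.
\end{equation}
By Lemmas \ref{inner} and \ref{red}(c), $\int_{\Sigma_{a_0}}R\phi_{a_0}=-\frac12\langle\nabla\cB(a_0),\phi\rangle$. So \eqref{force}, \eqref{variance} and \eqref{small} give \eqref{balance}.\smallskip

\noindent\emph{Step 5: the energy.} We have the pointwise identity
\[e=\partial_t\Psi(u)+\frac q{2\e}|\nabla z-\nabla t|^2.\]
We claim that the last term has integral $o(\e^2)$. Let $N=\max\{-\partial_tz,0\}$. Since $|\partial_tz-1|\leq|P|+|\nabla^\top z|^2+2N$, by \eqref{small} it suffices to prove $\int\frac q\e N^2=o(\e^2)$. By \eqref{flat}, $N$ is supported in $\{|z|\geq L_j\e\}$ for some $L_j\to\infty$. On that set,
\[\dv(bq\nabla z)=\frac q\e\big[(3u^2-1)|\nabla z|^2+2u^2\big]\geq\frac q\e.\]
Multiply by $N^2$, integrate by parts, and apply the Cauchy-Schwarz inequality. This gives
\[\int\frac q\e N^2\leq C\e^2\int_{\{N>0\}}\frac q\e\big(1+|\nabla^2z|^2\big)\leq\frac{C\e^2}{L_j}\int\frac w\e\big(1+|\nabla^2z|^2\big)=o(\e^2),\]
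and proves the claim. The volume element is $\big(1-\frac12Vt^2+O(\e^2|t|+|t|^3)\big)dt\,d\Gamma$. Therefore
\[E_\e(u)=2\sigma|\Gamma|-\frac12\int Vt^2e+o(\e^2),\]
and \eqref{variance} gives \eqref{energy}.
\end{proof}

\subsection{Construction of solutions}

\begin{proof}[Proof of Theorem A(ii)]
We use the Fermi coordinates of $\Sigma_a$. All estimates are uniform in $a\in\overline D$.\smallskip

\noindent\emph{Step 1: approximate solutions.} Put $u=U(y,s)$ with $s=(t-f(y))/\e$. For $\mu\in K$, the equation $\e^2\Delta u-W'(u)=\e\,m_a\mu\,\HH'(s)$ reads
\[(1+|\nabla f|^2)U_{ss}-W'(U)+\e(H_t-\Delta_{g_t}f)U_s-2\e\langle\nabla f,\nabla U_s\rangle+\e^2\Delta_{g_t}U=\e\,m_a\mu\,\HH',\]
with coefficients evaluated at $t=f+\e s$. We solve it by formal series
\[U=\HH+\sum_{i\geq2}\e^iU_i,\qquad f=\sum_{i\geq2}\e^if_i,\qquad\mu=\nabla\cA(a)+\sum_{i\geq2}\e^i\mu_i.\]
We work with functions whose derivatives of all orders are $O(e^{-c|s|})$ for every $c<\sqrt2$. In this class, $L_0=\partial_s^2-W''(\HH)$ is invertible on the orthogonal complement of $\HH'$.

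The terms of order $\e$ cancel by Lemma \ref{red}(a). At order $\e^2$ we get $L_0U_2=Vs\HH'$, which is solvable. At order $\e^{i+1}$, $i\geq2$, we get
\[L_0U_{i+1}=(J_af_i+m_a\mu_i)\HH'+F_i,\]
where $F_i$ is determined by the earlier terms. By Lemma \ref{red}(d), there are unique $f_i\perp m_aK$ and $\mu_i\in K$ for which this is solvable. Since $F_2=-\frac12\ddot H_as^2\HH'-H_a\partial_sU_2$, we have $J_af_2+m_a\mu_2=\kappa\ddot H_a+O(|\nabla\cA|)$. Pairing with $\phi_a$ and using Lemma \ref{red}(a)--(c),
\begin{equation}\label{mu2}
\mu_2=-\kappa\nabla\cB(a)+O(|\nabla\cA(a)|).
\end{equation}

Truncate the series at a high order to get $U,f,\bar\mu$. Let $\chi(t)$ be a cutoff supported in the tube and equal to $1$ near $0$. Set $\bar u=\chi U+(1-\chi)\sgn t$, extended by $\pm1$, and $\Xi_\mu=\chi\,m_a\mu\,\HH'(s)$. Then
\begin{equation}\label{approx}
\e^2\Delta\bar u-W'(\bar u)=\e\,\Xi_{\bar\mu}+O(\e^{2n+8})\quad\text{in }C^1.
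\end{equation}

\noindent\emph{Step 2: linear theory.} Let $L=\e^2\Delta-W''(\bar u)$. We claim that, for $D$ and $\e$ small, the compression of $L$ to $\{\Xi_\mu\mid\mu\in K\}^\perp$ has no eigenvalue in $[-c\e^2,c\e^2]$. Otherwise there are sequences $a\to0$, $\e\to0$, $\eta\to0$, $\mu\in K$, and functions $v$ orthogonal to all $\Xi_{\mu'}$, such that
\[Lv=\e^2\eta v+\Xi_\mu,\qquad\|v\|_2^2=\e.\]
Then $\int\e^2|\nabla v|^2+W''(\bar u)v^2=o(\e^3)$. Take a fixed partition $\chi_1^2+\chi_2^2=1$, with $\chi_1$ supported in the tube and equal to $1$ near $\Sigma$. Let $\tilde v=\Theta^{1/2}\chi_1v$, where $\Theta\,dt\,d\Sigma_a$ is the volume element. Localizing, conjugating by $\Theta^{1/2}$, and replacing $W''(\bar u)$ by $W''(\HH(s))$ each change the quadratic form by at most $C\e^2\|v\|_2^2$ in the lower bound below. On each normal line write $\tilde v=\psi(y)\HH'(s)+v^\perp$, with $v^\perp$ orthogonal to $\HH'(s)$. The spectral gap of $L_0$ and the positivity of $W''(\pm1)$ give
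\[\|\chi_2v\|_2^2+\|v^\perp\|_2^2+\e^2\|\nabla_y\tilde v\|_2^2\leq C\e^3.\]
Thus $v=\psi\HH'(s)+O(\e^{3/2})$ in $L^2$. Since $\nabla f=O(\e^2)$, the functions $\psi$ are bounded in $W^{1,2}$. A subsequence converges in $L^2$ to some $\psi_0\neq0$ with $\psi_0\perp K$.

Differentiate \eqref{approx} in $t$. The tangential derivatives of $\bar u$ and of $\e\partial_t\bar u$ are $O(\e e^{-|s|})$. So, for smooth $\varphi(y)$,
\[L(\e\varphi\,\partial_t\bar u)=\e^2(J_a\varphi)\HH'+\e\varphi\,m_a\bar\mu\,\HH''+O(\e^3e^{-|s|}+\e^4).\]
Pair this with $v$, using $\int\HH'\HH''=0$ and $\bar\mu\to0$. After division by $2\sigma\e^3$ we obtain
\[\int_\Sigma\psi_0J\varphi=\e^{-2}\Big(\int_\Sigma\mu\varphi+o(|\mu|)\Big)+o(1).\]
Taking $\varphi\in K$ shows that $\e^{-2}\mu\to0$. Taking general $\varphi$ then gives $J\psi_0=0$, a contradiction.

Consequently, the problem $Lv=F+\e\,\Xi_\mu$, with $v$ orthogonal to all $\Xi_{\mu'}$, has a unique solution $(v,\mu)$, and $\|v\|_2\leq C\e^{-2}\|F\|_2$. Pairing with $\Xi_\mu$ gives $|\mu|\leq C\e^{-7/2}\|F\|_2$. Elliptic estimates on balls of radius $\e$ then give
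\[\|v\|_\infty+|\mu|\leq C\e^{-n-2}\|F\|_\infty.\]

\noindent\emph{Step 3: conclusion.} By this estimate, \eqref{approx} and the contraction principle, there are $u_a=\bar u+v$ and $G_\e(a)=\bar\mu+\mu$, with $\|v\|_\infty+|\mu|\leq C\e^{n+6}$, such that
\begin{equation}\label{forced}
\e^2\Delta u_a-W'(u_a)=\e\,\Xi_{G_\e(a)}.
\end{equation}
They depend continuously on $a$ by the implicit function theorem. The estimate for $G_\e$ follows from \eqref{mu2}. If $G_\e(a)=0$, then $u_a$ solves \eqref{AC}. Since $u_a=\HH(s)+O(\e^2)$ in the tube and $\e|\nabla v|=O(\e^{n+6})$, the convergence statement follows.
\end{proof}

\begin{proof}[Proof of Theorem A(iii)]
If $K=0$, apply part (ii). Otherwise $K$ is spanned by a positive function, which identifies $K$ with $\R$, and $\Sigma_a\subset M_\pm$ for $\pm a>0$. Let $u_j$ be solutions whose nodal sets converge to $\Sigma$. By part (ii), it suffices to show that, for each small $\alpha>0$, the function $G_{\e_j}$ vanishes somewhere in $[-\alpha,\alpha]$ for large $j$.

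Suppose not. Reversing $\nu$ and replacing $u_a$ by $-u_{-a}$ if necessary, we may assume $G_{\e_j}>0$ on $[-\alpha,\alpha]$. By \eqref{forced}, the $u_a$ are then subsolutions and not solutions. Since $M_+$ is connected, we may also assume that $u_j>0$ on $M_+$ outside a thin collar of $\Sigma$.

We use a standard comparison. Let $v$ be a subsolution that is positive in $\Omega$ and vanishes on $\partial\Omega$, and let $\bar v$ be a supersolution that is positive on $\overline\Omega$. Then $v\leq\bar v$. Indeed, if $m=\max v/\bar v>1$, then at the maximum point $0\leq\e^2\Delta(m\bar v-v)\leq(m-m^3)\bar v^3<0$.

Apply this to $(u_\alpha,u_j)$ on $\{u_\alpha>0\}$ and to $(-u_j,-u_\alpha)$ on $\{u_j<0\}$. Elsewhere $u_\alpha\leq0\leq u_j$. So $u_\alpha\leq u_j$ on $M$. By continuity in $a$ and the strong maximum principle, $u_a<u_j$ for all $a\in[-\alpha,\alpha]$. But $u_{-\alpha}>0$ on a fixed neighborhood of $\Sigma$, in which $u_j$ has a zero. This is a contradiction.
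\end{proof}

\subsection{Criteria and analytic metrics}

\begin{proof}[Proof of the Corollary]
The necessary conditions in (a) and (b) follow from \eqref{balance}. In (a), $\e^{-2}G_\e\to-\kappa\nabla\cB$ uniformly. By degree theory, $G_\e$ has zeros converging to any nondegenerate critical point of $\cB$. In (b), suppose $\cB'(0)\cA'(a)>0$. For small $\e$, the numbers $G_\e(0)$ and $G_\e(a)$ have opposite signs, so $G_\e$ vanishes between $0$ and $a$. Now let $a\to0$.

For (c), the Gauss equation and the Gauss-Bonnet formula give, for any two-sided surface $\Gamma$,
\[\cB(\Gamma)=\int_\Gamma\tr_\Gamma\Ric-4\pi\chi(\Gamma)+\int_\Gamma H^2=-\frac d{ds}\Big|_{s=0}|\Gamma|_{g(s)}-4\pi\chi(\Gamma)+\int_\Gamma H^2.\]
Carry out the reduction of Section \ref{reduced} for the $g(s)$-area of the same graphs. The reduced area $\cA_s(a)$ is smooth in $(a,s)$, and $\partial_s\cA_s(a)|_{s=0}=\frac d{ds}|_{s=0}|\Sigma_a|_{g(s)}$ because $\mathsf M(v_a)\in K$. Hence
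\[\nabla\cA_s=\nabla(\cA-s\cB)+O(s^2+s|\nabla\cA|).\]
The arguments for (a) and (b), with $s$ in place of $\kappa\e^2$, show that $\nabla\cA_s$ has zeros tending to $0$ under exactly the same conditions.
\end{proof}

\begin{rmk}
When $\dim K=1$ and $\cA'''(0)\cB'(0)\neq0$, criterion (b) reads $\cA'''(0)\cB'(0)>0$. Both signs occur. Let $\Sigma$ be connected and let $\phi$ span $K$. Replacing $g_t$ by $e^{2t^3\psi}g_t$ near $\Sigma$ adds $6(n-1)\int\psi\phi^3$ to $\cA'''(0)$ and $-6(n-1)\int\psi\phi$ to $\cB'(0)$. If $\phi$ is not constant, these two numbers can be prescribed independently.
\end{rmk}

\begin{proof}[Proof of Theorem B]
By the analytic implicit function theorem, $\cA$ and $\cB$ are analytic near $\overline D$, as in \cite{Simon}. Let $\mathcal S$ be the set of critical points $a_0\in\overline D$ of $\cA$ for which $(a_0,\nabla\cB(a_0))$ lies in the closure of
\[\{(a,\ell\,\nabla\cA(a))\mid a\in\overline D,\ \ell\in\R\}.\]
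This is a subanalytic set. By \eqref{balance}, it contains every $a_0\in D$ for which $\Sigma_{a_0}$ is a multiplicity one limit interface.

A real-valued analytic function admits Thom stratifications compatible with any given subanalytic sets \cite{KP,Loi}. That is, $\overline D$ has a finite $C^1$ stratification with connected strata, such that $\mathcal S$ is a union of strata, $\cA$ has constant rank on each stratum, and the following holds. If points $a_i$ of a stratum $X$ converge to a point $a_0$ of a stratum $Y$, then every limit of $\ker d(\cA|_X)_{a_i}$ contains $\ker d(\cA|_Y)_{a_0}$.

For $Y\subset\mathcal S$, the last kernel is all of $T_{a_0}Y$. So every limit of vectors $\ell_i\nabla\cA(a_i)$ with $a_i\to a_0$ is orthogonal to $T_{a_0}Y$. In particular $\nabla\cB(a_0)\perp T_{a_0}Y$, and $\cB$ is constant on $Y$. Hence $\cB(\mathcal S)$ is finite. By continuity, $\cB=\cB(0)$ at all points of $\mathcal S$ close to $0$.
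\end{proof}

\section{Min-max theory and Proof of Theorem C}\label{minmax}

Recall that $c_\e(p)$ is the infimum of $\sup_XE_\e$ over compact symmetric sets $X\subset W^{1,2}(M)$ of $\mathbb Z_2$-cohomological index at least $p+1$. These sets include the images of odd maps from $S^p$. Besides the limit $c_\e(p)\to2\sigma\omega_p$, we use two known results.
\begin{enumerate}
\item[(M1)] For each $p$ and all small $\e$, a $p$-min-max solution exists \cite{GG}.
\item[(M2)] Let $3\leq n\leq7$ and $\Ric>0$. Every sequence of solutions with $\e_j\to0$, bounded index, and energy bounded above and away from $0$ has a subsequence with a smooth, two-sided, multiplicity one limit interface.
\end{enumerate}
Statement (M2) is due to Chodosh and Mantoulidis \cite{CM} for $n=3$, and is Theorem 1.4 of the recent preprint \cite{LLWWWW} in general. For mountain pass solutions, multiplicity one was proved by Bellettini \cite{Bellettini}. When $\Ric>0$ we have $H^1(M;\mathbb Z)=0$, so two-sided hypersurfaces are separating. The next lemma uses the familiar sweepout by parallel hypersurfaces.

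\begin{lem}\label{path}
Let $\Ric\geq k>0$ and let $\Gamma$ be separating. Then $\omega_1\leq|\Gamma|\exp(\|H\|_\infty^2/2k)$. If $\Gamma$ is minimal, then $c_\e(1)\leq2\sigma(|\Gamma|-\kappa\e^2\cB(\Gamma))+O(\e^3)$.
\end{lem}

\begin{proof}
Let $d$ be the signed distance to $\Gamma$, and $\alpha(t)$ the area of $\{d=t\}$ off the cut locus. Along normal geodesics, up to the cut locus, the volume density satisfies $\partial_t^2\log\Theta\leq-k$. Hence
\begin{equation}\label{HK}
\alpha(t)\leq\int_\Gamma e^{Ht-kt^2/2}.
\end{equation}
The functions $u_s=\HH((d-s)/\e)$, $s\in[-\infty,\infty]$, form a path from $1$ to $-1$. Together with their negatives they form an odd loop. So
\[c_\e(1)\leq\sup_sE_\e(u_s)=\sup_s\int_\R q(r)\,\alpha(s+\e r)\,dr.\]
The first claim follows from \eqref{HK} by letting $\e\to0$. If $\Gamma$ is minimal, then $\alpha(t)\leq|\Gamma|-\frac12\cB(\Gamma)t^2+C|t|^3$ for all $t$. Thus
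\[\tfrac1{2\sigma}E_\e(u_s)\leq|\Gamma|-\tfrac12\cB(\Gamma)(s^2+2\kappa\e^2)+C(|s|^3+\e^3).\]
Since $\cB(\Gamma)>0$, this gives the desired bound for $|s|\leq s_0$, with $s_0$ small. For $|s|\geq s_0$, \eqref{HK} gives $E_\e(u_s)\leq2\sigma|\Gamma|-c$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $\mathcal C_p$ be the set of limit interfaces of $p$-min-max solutions, and put
\[\beta(\e)=\frac{2\sigma\omega_p-c_\e(p)}{2\sigma\kappa\e^2}.\]
By (M1) and (M2), every sequence $\e_j\to0$ has a subsequence along which $p$-min-max solutions converge with multiplicity one to some $\Sigma\in\mathcal C_p$. All members of $\mathcal C_p$ arise in this way and have area $\omega_p$. For such a sequence, Theorem A(i) gives $|\nabla\cA(a_j)|\leq C\e_j^2$ and
\begin{equation}\label{beta}
\beta(\e_j)=\cB(\Sigma)-\frac{\cA(a_j)-\omega_p}{\kappa\e_j^2}+o(1).
\end{equation}

Let $p=1$. The first part of Lemma \ref{path}, applied to $\Sigma_{a_j}$, gives $\cA(a_j)\geq\omega_1-C\e_j^4$. So $\limsup\beta(\e_j)\leq\cB(\Sigma)$. The second part gives $\liminf\beta(\e_j)\geq\cB(\Gamma)$ for every two-sided minimal $\Gamma$ of area $\omega_1$, including $\Sigma$. Hence $\Sigma$ maximizes $\cB$ among these hypersurfaces, and $\beta(\e)$ converges to the maximum.

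Now let $g$ be analytic. The \L ojasiewicz inequality $|\cA(a)-\cA(0)|^{\theta}\leq C|\nabla\cA(a)|$, with $\theta<1$, gives $\cA(a_j)-\omega_p=o(\e_j^2)$. By \eqref{beta}, $\beta(\e_j)\to\cB(\Sigma)$. By a diagonal argument and (M2), $\mathcal C_p$ is compact under multiplicity one varifold convergence. By Allard's theorem \cite{Allard}, it is compact in the smooth topology. Theorem B then shows that $\cB(\mathcal C_p)$ is finite.

So $\beta(\e)$ is bounded and has finitely many limit points as $\e\to0$. It is also continuous, because $E_{\e'}\leq\max\{\e/\e',\e'/\e\}E_\e$. Therefore it converges to a number $\beta_p$, and $\cB=\beta_p>0$ on $\mathcal C_p$.
\end{proof}

\section{Arbitrary multiplicity and Proof of Theorem D}\label{any}

\subsection{An obstruction of Kazdan-Warner type}

\begin{proof}[Proof of Theorem D]
Let $\phi\neq0$ be a Jacobi field, and fix $k>0$ with $\Ric_g>-k$. With $\chi$ a cutoff equal to $1$ near $0$, set
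\[g'=dt^2+\exp\big(2\Lambda\,\chi(t/r_0)\,t^3\phi\big)\,g_t.\]
For fixed $\Lambda$, these metrics converge to $g$ in $C^2$ as $r_0\to0$, and they have the same $2$-jet as $g$ along $\Sigma$. We will take $r_0$ so small that $\Ric_{g'}\geq-k$. The Fermi coordinates and $J$ are unchanged. The term $R\phi$ of Lemma \ref{inner} becomes $R\phi+3(n-1)\Lambda\phi^2$.

Consider a nonconstant solution for $g'$ with $Z\subset\{|t|\leq r/2\}$. We first claim that there is $C_0=C_0(n,k)$ such that, for every smooth $\psi>0$ on $\Sigma$ and all small $\e$,
\begin{equation}\label{cover}
\int\psi\xi\geq-C_0\int\psi t^2e,\qquad\int t^2e\geq c\e^{n+1}.
\end{equation}
The threshold for $\e$ may depend on $\psi$, $r$ and $g'$. Let $\{x_i\}$ be a maximal $2\e$-separated subset of $Z$. By Lemmas \ref{bochner} and \ref{decay},
\[\xi\geq-k\e w\geq-Ck\e\sum_ie^{-c\dist(\cdot,x_i)/\e}.\]
So $\int\psi\xi\geq-Ck\e^{n+1}\sum_i\psi(x_i)$. On the disjoint balls $B_\e(x_i)$ we have $e\geq c/\e$ and $|\nabla t|=1$. So $\int_{B_\e(x_i)}\psi t^2e\geq c\e^{n+1}\psi(x_i)$. For small $\e$ these constants depend only on $n$, which proves \eqref{cover}.

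Next we choose $\psi\geq1+|\phi||A|$ and $\Lambda$, independently of $r_0$, so that
\begin{equation}\label{positive}
R\phi+3(n-1)\Lambda\phi^2-\tfrac12\Delta\psi-(V+C_0)\psi\geq2\quad\text{on }\Sigma.
\end{equation}
The compact set $\{\phi=0\}$ has measure zero, by unique continuation. Let $0\leq\eta\leq1$ be smooth, equal to $1$ on this set, and with support of small measure. Let $\bar\eta$ be its mean. The solution of $-\Delta\psi_0=\eta-\bar\eta$ with mean zero is uniformly small. Adding a small constant, we obtain $\psi_1>0$ with $-\frac12\Delta\psi_1-(V+C_0)\psi_1>0$ on $\{\phi=0\}$. For $\psi$ a large multiple of $\psi_1$, the inequality \eqref{positive} holds strictly near $\{\phi=0\}$ for all $\Lambda\geq0$. For large $\Lambda$ it holds everywhere.

Now fix $r_0$, and apply Lemma \ref{inner} for $g'$ with this pair $(\phi,\psi)$. Choose $r$ so small that, on $\{|t|<r\}$, we have $|S|\leq\psi$ and the remainder in $\tr S$ is at most $t^2$ in absolute value. Since $H=0$ and $J\phi=0$, \eqref{cover} and \eqref{positive} give
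\[O(e^{-c/\e})=\int\langle T,\nabla X\rangle\geq\int t^2e\geq c\e^{n+1}.\]
This is impossible for small $\e$. So no nonconstant solution with small $\e$ has its nodal set in $\{|t|\leq r/2\}$.
\end{proof}

\subsection{The example}
On $S^n\subset\R^{n+1}$ write $(x_1,x_2)=\rho(\cos\theta,\sin\theta)$. The round metric is $g_++\rho^2d\theta^2$, where $g_+$ is the round metric of an $(n-1)$-dimensional hemisphere. Let $\chi$ be a smooth nondecreasing function that vanishes near $0$ and has $\chi(1)>0$. For small $\eta>0$, set
\[g=g_++\rho^2e^{2\varphi}d\theta^2,\qquad\varphi=\eta\,\chi(\rho)\cos^2\theta.\]
This metric has positive sectional curvature; say $\Ric\geq k>0$. The equators $\Sigma^\theta=\{x_1\sin\theta=x_2\cos\theta\}$, $\theta\in\R/\pi\mathbb Z$, are totally geodesic round unit spheres.\smallskip

\noindent\emph{Only $\Sigma^0$ and $\Sigma^{\pi/2}$ are limit interfaces.} These two are fixed by reflections, so they are nodal sets of odd solutions, as in \cite{ChenGaspar}. Suppose that nodal sets converge to $\Sigma^{\theta_0}$, with $\sin2\theta_0\neq0$. Let $\nu$ be the unit vector along $\partial_\theta$. Testing $\dv T=0$ with $\partial_\theta$ gives
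\[\int\chi(\rho)\sin2\theta\ T(\nu,\nu)=0.\]
By Lemma \ref{bochner}, $T(\nu,\nu)\geq\xi\geq k\e q/2$. The factor $\chi(\rho)\sin2\theta$ does not change sign near $\Sigma^{\theta_0}$, and the complement of that neighborhood contributes $O(e^{-c/\e})$. A ball of radius $\e$ around a nodal point with $\rho$ close to $1$ contributes at least $c\e^{n+1}$ in absolute value. This is a contradiction.\smallskip

\noindent\emph{The $\Sigma^\theta$ are the two-sided minimal hypersurfaces of least area.} Let $\Gamma$ be two-sided and minimal, with signed distance $d$. Choose $s$ so that $\{d>s\}$ has half of the round volume. Since $g$ dominates the round metric, \eqref{HK} and the isoperimetric inequality give $|S^{n-1}|\leq|\Gamma|e^{-ks^2/2}$. If $|\Gamma|=|S^{n-1}|$, then $s=0$, and $\Gamma$ is a round equator whose areas in the two metrics agree. Then $\varphi\,d\theta$ vanishes along $\Gamma$. As $\Gamma$ meets $\{\rho=1\}$, it must be one of the $\Sigma^\theta$. For $n\leq7$, Section \ref{minmax} now gives $\omega_1=|S^{n-1}|$. So $\theta\mapsto\Sigma^\theta$ is an optimal sweepout, and all its slices are Almgren-Pitts min-max hypersurfaces.\smallskip

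\noindent\emph{Allen-Cahn min-max selects $\Sigma^{\pi/2}$.} The function $\rho e^\varphi$ is a Jacobi field on each half of $\Sigma^\theta$. Hence $V=-\Delta(\rho e^\varphi)/(\rho e^\varphi)$, and
\[\cB(\Sigma^\theta)=(n-1)|S^{n-1}|-\int_{\Sigma^\theta}\big(2\langle\nabla\log\rho,\nabla\varphi\rangle+|\nabla\varphi|^2\big).\]
Both terms in the integrand are nonnegative, and the integral vanishes only for $\theta=\pi/2$. By Theorem C, for $n\leq7$ the only limit interface of $1$-min-max solutions is $\Sigma^{\pi/2}$.

\end{document}
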